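# Free orthogonal quantum group factors of finite nonzero 1-bounded entropy

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\mathcal L_N=L^\infty(O_N^+)$, with fundamental matrix $u$. Let $h$ denote the 1-bounded entropy of Jung and Hayes [J, H], an isomorphism invariant of tracial von Neumann algebras. We use the following known results.

- $\mathcal L_N$ is a II$_1$ factor for $N\ge3$ (Vaes–Vergnioux [VV]).
- It is Connes embeddable for $N\ge 4$, so $h(\mathcal L_N)\ge0$ (Brannan–Collins–Vergnioux [BCV]).
- It is strongly 1-bounded for $N\ge3$ (Brannan–Vergnioux [BV]). Equivalently, $h(\mathcal L_N)<\infty$ [H, Proposition A.16].
- Every II$_1$ factor satisfies $h(M^t)=t^{-2}h(M)$ (Hayes–Jekel–Kunnawalkam Elayavalli [HJK]).

The paper [HJK] leaves open whether any tracial von Neumann algebra has $0<h<\infty$. To my knowledge this has remained open, no two of the factors $\mathcal L_N$, $N\geq 3$, have been distinguished, and none of their fundamental groups is known.

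**Theorem.** There are $c_0>0$ and $N_0$ such that
$$c_0\sqrt N\le h(\mathcal L_N)<\infty\qquad(N\ge N_0).$$

The lower bound is new. With the amplification formula it immediately gives the following.

**Corollary.**

1. The factors $\mathcal L_N$ fall into infinitely many isomorphism classes, and each class contains only finitely many of them.
2. For $N\ge N_0$, the fundamental group of $\mathcal L_N$ is trivial.
3. Every number in $(0,\infty)$ is the 1-bounded entropy of a II$_1$ factor.

By Raum's isomorphism $B_{N+1}^+\cong O_N^+$ [R], the theorem also holds for the bistochastic quantum groups. I do not prove that all the $\mathcal L_N$ are pairwise non-isomorphic.

**Method.** The construction resembles free complexification, as used by Banica [Ba2] and Raum [R]: multiply $u$ on the right by a unitary in a free product, and analyse the result through the fusion rules of $u$. Here the multiplier is a matrix-valued free diffusion. We use the fusion rules to design it so that the product has self-adjoint entries again at a finite time. The product is then a new copy of $u$ that is correlated with Gaussian noise, and this forces positive entropy.

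The noise follows the shift structure of Vergnioux's quantum Cayley tree [Ve, BV]. Cancelling an error with the quadratic term of an oscillation is Nash's idea from the $C^1$ embedding theorem. Shlyakhtenko [S] used free diffusions to bound microstate spaces from below.

## 2. Conventions

Throughout, $N$ is sufficiently large. The constants $C$, and those in $O(\cdot)$, are absolute.

**Matrices.** For a matrix $X$ over a tracial algebra, put $\bar X=(X_{ab}^*)$ and $X^{\mathsf t}=(X_{ba})$. The normalized scalar trace is $\tau$. The algebra-valued trace over matrix indices is $\operatorname{Tr}$, and $\operatorname{tr}=\operatorname{Tr}/N$. For $N\times N$ matrices, $\|\bar X\|\le N\|X\|$. We write $(A\boxtimes B)_{kl,ij}=A_{ki}B_{lj}$.

**Temperley–Lieb calculus.** A *leg* is a tensor factor $\mathbb C^N$. Let $\cup=\sum_a|aa\rangle$ and $\cap=\cup^*$. The maps $\cup^i,\cap^i$ create or contract two adjacent legs that have $i$ legs to their right. Let $e_i$ be $\cup\cap$ on legs $i,i+1$, counted from the left.

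These maps generate the intertwiners of $O_N^+$. Its irreducible representations $u^{(n)}$ live on the ranges of the Jones–Wenzl projections $p_n$ [Ba1]. Let $d_n=\operatorname{Tr}p_n$, and define $q<1$ by $q+q^{-1}=N$. Then
$$q^{-n}\le d_n\le2q^{-n},\qquad 1/N\le d_{n-1}/d_n\le q\le 2/N,\qquad d_{n-1}/d_n\to q.$$
The projection $p_n$ kills cups and caps. Tracing out its first or last leg gives $(d_n/d_{n-1})p_{n-1}$. We use the Frenkel–Khovanov formula [FK]:
$$p_m=(1\otimes p_{m-1})\sum_{i=0}^{m-1}(-1)^i\frac{d_{m-1-i}}{d_{m-1}}e_1\cdots e_i.\tag{1}$$
Its mirror image gives
$$v_n:=\sqrt{\tfrac{d_{n-1}}{d_n}}\,(p_n\otimes1)\cup^0=\sqrt{\tfrac{d_{n-1}}{d_n}}\sum_{i=0}^{n-1}(-1)^i\frac{d_{n-1-i}}{d_{n-1}}\cup^ip_{n-1}.\tag{2}$$
We have $v_n^*v_n=p_{n-1}$ and $v_n^*\cup^i=0$ for $i\ge1$. The fusion rule reads $p_n\otimes1=p_{n+1}+v_nv_n^*$.

**The free product.** Let $s(t)=(s_{ab}(t))$ be a matrix of free circular Brownian motions of variance $t/N$. Put $\mathcal M=\mathcal L_N*W^*(s_{ab}(t):t\ge0)$, with its natural filtration $\mathcal M_t$.

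The coproduct extends to $\alpha:\mathcal M\to\mathcal L_N\bar\otimes\mathcal M$, fixing the $s_{ab}(t)$, with $(\mathrm{id}\otimes\tau)\alpha=\tau(\cdot)1$. This is checked on alternating centred words. The classical group $O_N$ acts by $\beta_g(u)=ug$ and $\beta_g(s)=g^{\mathsf t}sg$.

A matrix $A$ is *covariant of level $n$* if $p_nA=A$ and $\alpha(A_{ki})=\sum_l u^{\boxtimes n}_{kl}\otimes A_{li}$. An $N\times N$ matrix $U$ is *admissible* if it is covariant of level 1 and $\beta_g(U)=Ug$ for all $g$.

An admissible unitary $V$ with $V=\bar V$ has the same distribution as $u$. Indeed, $u\mapsto V$ defines a homomorphism $\phi$ with $(\mathrm{id}\otimes\tau\phi)\Delta=\tau\phi(\cdot)1$, so $\tau\phi$ is the Haar state.

## 3. Approximate fusion rules

In §§3–5, fix a time $t$ and an admissible unitary $U$ over $\mathcal M_t$ with
$$\|U-\bar U\|\le\varepsilon\le1/N.$$
Let $P$ be the $\alpha$-fixed algebra of $\mathcal M_t$, and let
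$$\mathcal Q=\{x\in M_N(P):\beta_g(x)=g^{\mathsf t}xg\text{ for all }g\}.$$
For $x\in\mathcal Q$ we have $\tau(x_{ab})=\delta_{ab}\tau(x)$. The matrix $W=U^{\mathsf t}U$ lies in $\mathcal Q$, and $\|W-1\|\le\varepsilon$.

Define the homomorphism $\sigma:P\to M_N(P)$ by $\sigma(x)=U^*xU$. Applied entrywise to a matrix, it adds a last leg.

**Lemma 1.** Put $w_0=1$ and $w_1=U$, and let $w_{n+1}$ be the polar part of $p_{n+1}(w_n\boxtimes U)p_{n+1}$. Then $w_n$ is covariant of level $n$ and $w_n^*w_n=w_nw_n^*=p_n$. Uniformly in $n$,
$$w_n\boxtimes U=w_{n+1}+v_nw_{n-1}v_n^*+O(\varepsilon),\tag{3}$$
$$v_n^*(w_n\boxtimes U)=w_{n-1}v_n^*(1\otimes W)+O(\varepsilon/N).\tag{4}$$

*Proof.* Let $X=w_n\boxtimes U$ and $\delta_n=\|v_n^*X-w_{n-1}v_n^*\|$. We prove $\delta_n\le2\varepsilon$ by induction. Since $\cap(U\boxtimes U)=\cap(1\otimes W)$, formula (4) is exact for $n=1$.

The operator $X$ is unitary on $p_n\otimes1$. So its off-diagonal blocks for $p_{n+1}+v_nv_n^*$ have norm at most $\delta_n$, and its $p_{n+1}$ block is within $\delta_n^2$ of the unitary $w_{n+1}$. This proves (3) and gives
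$$w_{n+1}=Xp_{n+1}-v_nY+Y_0,\qquad\|Y\|\le\delta_n,\quad\|Y_0\|\le\delta_n^2.$$
Substitute this into $v_{n+1}^*(w_{n+1}\boxtimes U)=\sqrt{d_n/d_{n+1}}\,\cap^0(w_{n+1}\boxtimes U)$. The first summand gives exactly $w_nv_{n+1}^*(1\otimes W)$. The others contribute at most $q\delta_n+2\delta_n^2$, because $\|\cap^0(v_n\otimes1)\|\le\sqrt q$. This proves (4) for $n+1$, and $\delta_{n+1}\le2\varepsilon$. ∎

Decompose $u^{\boxtimes j}$ into irreducibles and replace each $u^{(l)}$ by $w_l$. Call the result $\tilde w_j$. It commutes with $p_j$, and (3) gives
$$\|U^{\boxtimes j}-\tilde w_j\|\le Cj\varepsilon,\qquad\|[1\otimes p_j,\sigma^j(X)]\|\le Cj\varepsilon\|X\|.\tag{5}$$

## 4. Noise

Let $s_\mu$, $\mu\in\{1,\dots,N\}^2$, be free circular variables of variance $1/N$, free from $\mathcal M_t$. Let $E$ be the expectation onto $\mathcal M_t$.

A *noise* is an $N\times N$ matrix whose entries are finite sums of elements $as_\mu b$ and $as_\mu^*b$, with $a,b\in\mathcal M_t$. Define the seminorm $\nu(H)=\nu(H^*)$ as the least constant such that
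$$\tau(H^*xHy)\le\nu(H)^2\tau(x)\tau(y)\qquad(x,y\in\mathcal Q_+).$$
Put $\Theta H=(UH)^{\mathsf t}U$ and $\Theta'H=U^*(HU^*)^{\mathsf t}$. If $U$ changes by $iU(H+H^*)$, then $U-\bar U$ changes by
$$iU\big[(H+\Theta'H)+(H+\Theta H)^*\big].\tag{6}$$
We therefore look for $H$ with $\Theta H\approx\Theta'H\approx-H$.

For covariant $A,B$ of level $n$ and a family $\omega=(\omega^\mu_{ab})$ of matrices over $P$, define a noise *of level $n$* by
$$[A,B;\omega]_{ab}=\sum_\mu\operatorname{Tr}(A^*s_\mu B\omega^\mu_{ab}),\qquad\mathcal N_n(\omega)=[w_n,w_n;\omega].$$
In $\mathcal N_n$ we identify $\omega$ with $p_n\omega p_n$. Define an $M_N(P)$-valued inner product by
$$\langle\omega,\omega'\rangle_{bb'}=\frac1{Nd_n}\sum_{\mu,a}\operatorname{Tr}\big(p_n(\omega^\mu_{ab})^*p_n\omega'^\mu_{ab'}\big),\qquad\|\omega\|=\|\langle\omega,\omega\rangle\|^{1/2}.$$
For a scalar family $T$, put $|T|_n^2=(N^2d_n)^{-1}\sum_{\mu,a,b}\|T^\mu_{ab}\|_{HS}^2$.

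**Lemma 2.**

1. Noises $H_n$ of distinct levels satisfy $\nu(\sum H_n)^2\le\sum\nu(H_n)^2$, and their mixed covariances vanish.
2. $\nu([A,B;T])\le\|A\|\|B\|\,|T|_n$.
3. If $H=\mathcal N_n(\omega)$, then $E(H^*H)=\langle\omega,\omega\rangle$ and $\nu(H)\le\|\omega\|$. Moreover, $E(HH^*)$ has scalar entries.
4. If $T$ is an $O_N$-invariant tensor and $\Omega$ is a matrix over $P$, then $\|\Omega T\|\le\|\Omega\|\,|Tp_n|_n$.

*Proof.* For $x\in P$, invariance of $\tau$ and Schur's lemma give
$$\tau(A_{ki}xA_{li'}^*)=d_n^{-1}(p_n)_{kl}\,\tau((A^*A)_{i'i}x).$$
The analogous expression for two distinct levels is zero. This proves (1). Applied to $w_n\omega$, the same argument shows that $E(HH^*)$ has scalar entries.

For $H=[A,B;\omega]$ and $x\in\mathcal Q_+$ we obtain
$$E(H^*xH)_{bb'}=\frac1{Nd_n}\sum_{\mu,a,a',i,i'}\tau\big((A^*A)_{i'i}x_{aa'}\big)\big((\omega^\mu_{ab})^*B^*B\omega^\mu_{a'b'}\big)_{ii'}.$$
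This contracts two positive matrices, so it is monotone in $A^*A$ and in $B^*B$. The remaining assertions follow from $\tau(x_{aa'})=\delta_{aa'}\tau(x)$. In (4), invariance makes the resulting scalar matrix a multiple of the identity. ∎

### The operators $\Theta$ and $\Theta'$ in coordinates

For a matrix $X$ over $P$ on $n$ legs, put
$$\pi_+(X)_{ac}=\sigma(X)(1\otimes|c\rangle\langle a|),\qquad\pi_-(X)_{ac}=v_n^*\pi_+(X)_{ac}v_n.$$
Define families of level $n\pm1$ by
$$(\vartheta_\pm\omega)_{bc}=\sum_a\pi_\pm(\omega_{ab})_{ac},\qquad(\vartheta'_\pm\omega)_{ca}=\sum_b\pi_\pm(\omega_{ab})_{cb}.$$

A *symbol* is an array $X_{ab}$ of maps from $m$ legs to $m+2$ legs. At any sufficiently large level it stands for the family $\langle\mu|\otimes1\otimes X_{ab}$. Identity legs on the left are suppressed.

The basic symbol is $Z_{ab}=|ab\rangle$. Tracing out the two $\mu$ legs gives
$$\langle\Omega Z,\tilde\Omega Z\rangle=\frac1{Nd_{n-2}}\operatorname{Tr}_{1,\dots,n-1}\big((p_{n-2}\otimes1\otimes1)\Omega^*p_n\tilde\Omega\big).\tag{7}$$
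In particular, $\langle Z,Z\rangle=z_n:=d_n/(N^2d_{n-2})\in[1-2q^2,1]$.

**Lemma 3.** The errors below lie in levels $n\pm1$ and are measured by $\nu$.

1. If $\omega=\Omega T$ with $T$ scalar, then
$$\Theta\mathcal N_n(\omega)=\mathcal N_{n+1}(\vartheta_+\omega)+\mathcal N_{n-1}(\vartheta_-\omega)+O\big(N\varepsilon\|\Omega\|\,|Tp_n|_n\big).$$
The same holds for $\Theta'$ and $\vartheta'_\pm$.
2. Up to $O(\varepsilon+N^Cq^n)$, we have $\Theta\mathcal N_n(Z)=\mathcal N_{n+1}(Z)$ and $\Theta'\mathcal N_n(Z)=\mathcal N_{n-1}(Z)$.

*Proof.* Directly from the definitions,
$$\Theta[A,B;T]=[A\boxtimes\bar U,B\boxtimes U;\tilde T],\qquad\tilde T_{bc}=\sum_aT_{ab}\otimes|c\rangle\langle a|,$$
$$\Theta'[A,B;T]=[A\boxtimes U,B\boxtimes\bar U;\hat T],\qquad\hat T_{ca}=\sum_bT_{ab}\otimes|b\rangle\langle c|.$$
Split the rows using $p_{n+1}+v_nv_n^*$. Both new tensors satisfy $|\cdot|_{n+1}\le2|T|_n$ and $|\cdot|_{n-1}\le N|T|_n$. Since $(w_n\Omega)\boxtimes U=(w_n\boxtimes U)\sigma(\Omega)$, part 1 follows from (3) and Lemma 2. The factor $N$ is lost only at the lower level.

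For part 2, we have $\vartheta_+Z=Z$. The symbol $(\vartheta'_+Z)_{ca}=|a\rangle\langle c|\otimes\cup$ is killed by $p_{n+1}$. Formula (2) gives $\vartheta_-Z=0$ and $\vartheta'_-Z=Z$, apart from the two cups meeting the $\mu$ legs. Those contribute $O(N^Cq^n)$.

It remains to remove the factor $N$ at the lower level. Take $T=p_nZp_n$. The last-leg trace of $v_nv_n^*$ is $(d_{n-1}/d_n)p_n$, so
$$|v_n^*\tilde T|_{n-1}=|\hat Tv_n|_{n-1}=|T|_n\le1.$$
Also $|\tilde Tv_n|_{n-1}\le N^Cq^n$ by (2).

For $\Theta$, both matrix arguments at the lower level are $w_{n-1}v_n^*+O(\varepsilon)$. Terms with one error involve $v_n^*\tilde T$ or $\tilde Tv_n$, so they obey the claimed bound. The term with two errors is $O(N\varepsilon^2)=O(\varepsilon)$.

For $\Theta'$, use (4) in the first argument. Up to $O(\varepsilon)$, the lower component is
$$W^*[w_{n-1},\,v_n^*(w_n\boxtimes\bar U);\,\hat Tv_n].$$
Replacing $W$ by $1$ and the second argument by $w_{n-1}v_n^*$ costs $O(\varepsilon)$. ∎

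## 5. Noise with prescribed covariance

For $X\in M_N(P)$ define
$$X'=(\cap\otimes1)(1\otimes\sigma(X)\cup)=\operatorname{Tr}_1(\sigma(X)e_1)=U^*(XU^{\mathsf t})^{\mathsf t},$$
$$\mathfrak d(X)=\|\operatorname{tr}X\|+\|\operatorname{tr}(UXU^*)\|.$$
We have $\operatorname{tr}X'=\operatorname{tr}(\bar UXU^{\mathsf t})$ and $\operatorname{tr}(UX'U^*)=\operatorname{tr}(XU^{\mathsf t}\bar U)$. Hence
$$\|X'\|\le N\|X\|,\qquad\mathfrak d(X')\le\mathfrak d(X)+C\varepsilon\|X\|.\tag{8}$$

Fix an integer $\gamma\ge2$ with $N\gamma^6\varepsilon\le1$, and put $L=\gamma^2$ and $r=\gamma\varepsilon$. Let
$$R=R^*\in\mathcal Q,\qquad\|R\|\le r,\qquad\mathfrak d(R)\le\varepsilon r.\tag{9}$$
We construct a correction to $Z$ that changes its covariance by approximately $2R$.

### 5.1. The correction

A *term* is a family $S\sigma^j(R)T$, where $S$ and $T=(T^\mu_{ab})$ are scalar $O_N$-invariant tensors. Its *size* is $\|S\|\,|Tp_n|_n$. Its norm is at most $r$ times its size. The maps $\vartheta_+,\vartheta'_+$ multiply sizes by at most 2, and $\vartheta_-,\vartheta'_-$ by at most $N$. If $T$ is written in symbol notation, then $|Tp_n|_n^2\le N^{-2}\|\sum_{a,b} T_{ab}^*T_{ab}\|$.

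Put
$$\xi_j=\sigma^j(\sigma(R)\cup),\qquad\psi_j=\sigma^j((1\otimes\xi_1)\cup).$$
These create two and four legs respectively, followed by $j$ further legs. Define
$$\Omega_j=\sigma^j(R)-q\,\sigma^{j+1}(\operatorname{Tr}R')+q^2\sigma^{j+1}(R').$$
Let $I_0=I_1=0$, and let $(I_j)_{ac}=\psi_{j-2}\otimes\langle ca|$ for $j\ge2$. Set
$$(J_0)_{ac}=-q^3\xi_1|c\rangle\langle a|,\qquad(J_j)_{ac}=(I_j)_{ac}+\sum_{i=j-1}^{j+3}(-q)^i\cap^i\psi_j(1\otimes|c\rangle\langle a|)\quad(j\ge1),$$
except that the summand with $j=1$, $i=0$ is replaced by $|c\rangle\langle a|\otimes\xi_0$, which has size at most 1.

A summand with $i\ge1$ has size at most $Nq^i$. Thus the terms of all the $J_j-I_j$ together have total size at most $C$. Each $I_j$ and each $\Omega_jZ$ also has size at most $C$. Finally, put
$$\Xi_j=\Omega_jZ+J_j,\qquad\Xi=\sum_{j\ge0}\chi_j\Xi_j,\qquad\chi_j=(1-j/L)_+.$$

In the *exact model*, $U=u$ and $R$ is replaced by a matrix $R^\circ$ of new free circular variables fixed by $\alpha$. There, $\sigma^j(\cdot)$ commutes with cups and caps on its $j$ added legs. Below, $o(1)$ denotes a sum of terms whose total size tends to zero as the level tends to infinity, with $N$ and $j$ fixed.

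**Lemma 4.** In the exact model, with $\Xi_{-1}=\Xi_{-2}=0$,
$$\vartheta_+\Xi_{j-1}+\vartheta_-\Xi_{j+1}=\Xi_j+o(1)\qquad(j\ge-1).$$
The same holds for $\vartheta'_\pm$.

*Proof.* We first show, with $\xi_{-1}=\xi_{-2}=0$, that
$$q^{-1}\pi_-(\xi_j)=\xi_{j-1}1-q\,\pi_+(\xi_{j-2})+(-q)^j\Xi_j+o(1).\tag{10}$$
In $v_n^*\xi_{j+1}(1\otimes|c\rangle\langle a|)v_n$, expand first $v_n$ and then $v_n^*$ by (2). After removing the overall factor $q$, the coefficients of $\cup^i$ and $\cap^i$ tend to $(-q)^i$. Cups meeting the $\mu$ legs contribute $o(1)$.

Suppose $j\ge1$. Every other cup except $\cup^0$ and $\cup^j$ commutes through $\xi_{j+1}$ and is killed by $v_n^*$.

The cup $\cup^0$ gives $\xi_{j+1}(1\otimes|ac\rangle)$. The caps act on this as follows.

| Cap | Result |
|---|---|
| $\cap^0$ | $\delta_{ac}\,\xi_{j-1}$ |
| $\cap^1$, if $j\ge2$ | $\pi_+(\xi_{j-2})_{ac}$ |
| $\cap^j$ | $\sigma^j(R)Z_{ac}$ |
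| $\cap^{j+1}$ | $\sigma^{j+1}(\operatorname{Tr}R')Z_{ac}$ |
| $\cap^{j+2}$ | $\sigma^{j+1}(R')Z_{ac}$ |

All remaining caps pass to the domain and are killed by $p_{n-1}$.

The cup $\cup^j$ gives $(-q)^j\psi_j(1\otimes|c\rangle\langle a|)$. For $j\ge2$, the cap $\cap^0$ turns this into $(-q)^jI_j$. The only other surviving caps are the five meeting the four created legs. For $j=1$ we use $\cap^0\psi_1=1\otimes\xi_0$. The total is $(-q)^jJ_j$.

If $j=0$, only $\cup^0$ survives, and it gives $|a\rangle\otimes\xi_1|c\rangle$. The caps $\cap^0,\cap^1,\cap^2$ give $\Omega_0Z$, the cap $\cap^3$ gives $J_0$, and the others vanish. This proves (10).

For an element $\eta$, both $\Theta$ and $\Theta'$ interchange $\eta1$ and $u^*\eta u$. Thus both act by $-1$ on $u^*\eta u-\eta1$. In the exact model Lemma 3(1) has no error, and $\mathcal N_n$ is injective by Lemma 2. So this identity also holds in coordinates.

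Apply it to the formal sum $\eta=\sum_jq^{-j-1}\xi_j$, with $\xi_j$ placed at level $k+j+1$. Each level involves only finitely many summands. By (10), the component of $u^*\eta u-\eta1$ at level $k+j$ is $(-1)^j\Xi_j+o(1)$. The lemma follows. ∎

**Transfer from the exact model.** In orthonormal bases of the irreducibles, the entries of the matrices $u^{(l)*}R^\circ_{ab}u^{(l)}$ are linearly independent. Map them linearly to the entries of $w_l^*R_{ab}w_l$. By (5), this sends $\sigma^j(R^\circ)$ to within $Cj\varepsilon r$ of $\sigma^j(R)$. Consequently:

> A linear identity in the exact model, among terms with $j\le CL$ and total size $\ell$, holds for our $U$ and $R$ with an error of norm at most $CL\varepsilon r\ell$.

### 5.2. Decay of correlations

For $0\le l<m$, put
$$F_{l,m}(X)=\frac{d_{m-l}}{d_m}\operatorname{Tr}_{1,\dots,l}\big(\sigma^{m-1}(X)p_m\big).$$

**Lemma 5.** For $l\ge1$,
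$$\|F_{l,m}(X)\|\le Cl(2q)^{l-1}\|X\|+C\big(\mathfrak d(X)+m\varepsilon\|X\|\big).$$
Moreover,
$$F_{1,2}(X)=-X'/d_2+O(\mathfrak d(X)),\qquad\|F_{2,3}(X)\|\le C\big((N^{-2}+\varepsilon)\|X\|+\mathfrak d(X)\big).$$

*Proof.* Write $p=1\otimes p_{m-1}$ and $Y=\sigma^{m-1}(X)$. Write (1) as $p_m=pG$, where $\|G\|\le4$. If $S=pS$ or $S=Sp$, then
$$\frac{d_{m-l}}{d_m}\|\operatorname{Tr}_{1,\dots,l}S\|\le\frac{Nd_{l-1}d_{m-l}}{d_m}\|S\|\le C\|S\|.$$
Now
$$Yp_m=pYG+(1-p)Yp_m-pY(1-p)G.$$
By (5), the last two summands contribute $O(m\varepsilon\|X\|)$. Consider the summands of $G$ in $pYG$.

- The summand $i=0$ contributes $O(\|\operatorname{tr}X\|)$.
- The summand $i=1$ contributes $-(d_{m-2}/d_m)F_{l-1,m-1}(X'^*)^*$.
- If $2\le i<l$, then $e_i$ acts only on traced legs. It cycles around the trace and kills $p$.
- The summands $i\ge\max(l,2)$ contribute $O(q^{l-1}\|X\|)$ in total, since $\|e_1\cdots e_i\|=N$.

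Therefore
$$\|F_{l,m}(X)\|\le q^2\|F_{l-1,m-1}(X'^*)\|+Cq^{l-1}\|X\|+C\big(\mathfrak d(X)+m\varepsilon\|X\|\big).$$
Iterating, with (8) and $q^2N\le2q$, proves the first assertion.

The formula for $F_{1,2}$ follows from $p_2=1-e_1/N$. For $F_{2,3}$, that formula bounds the summand $i=1$. The summand $i=2$ is $\frac N{d_2d_3}\operatorname{Tr}_1(p_2\sigma(X')e_1)$. It has norm $O(N^{-2}\|X\|)$, because $\|\operatorname{Tr}_1(Se_1)\|\le N\|S\|$. ∎

**Lemma 6.** If $|\lambda_j|\le3/L$ for $0\le j\le L$, then at all sufficiently large levels
$$\Big\|\sum_{j\le L}\lambda_j\Omega_jZ\Big\|+\Big\|\sum_{j\le L}\lambda_jI_j\Big\|\le CrL^{-1/2}.$$

*Proof.* The middle summand of $\Omega_j$ has norm $O(\varepsilon r)$ by (8). For the other two, let $X$ be $R$ or $q^2R'$. Each individual index contributes only $O(r/L)$. After relabelling, it therefore suffices to bound $\sigma^2(Y)Z$, where $Y=\sum_j\lambda_j\sigma^j(X)$.

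Dropping the middle projection in (7) gives
$$\|\sigma^2(Y)Z\|^2\le d_{n-2}^{-1}\|\operatorname{Tr}(p_{n-2}Y^*Y)\|.$$
For $i\le j$, the $(i,j)$ summand on the right is $\bar\lambda_i\lambda_j$ times
$$d_{i+1}^{-1}\operatorname{Tr}\big(\sigma^i(X)^*F_{j-i,j+1}(X)p_{i+1}\big).$$
By Lemma 5 this has norm at most $Cr^2(2^{i-j}+L\varepsilon)$. The total is at most $Cr^2(L^{-1}+L\varepsilon)\le Cr^2/L$.

For the second sum, shift the indices by two and extend $\lambda$ by zero. Put
$$Y_m=\sum_{j\le m}\lambda_j\,1^{\otimes(m-j)}\otimes\psi_j,\qquad\Lambda_m=d_m^{-1}\operatorname{Tr}(p_mY_m^*p_{m+4}Y_m).$$
Here $\|\psi_j\|\le Nr$ and $\|Y_m\|\le CNr$. Bounding the domain projection $p_n$ by $1^{\otimes2}\otimes p_{n-4}\otimes1^{\otimes2}$ shows that the desired squared norm is at most $CN^{-2}\|\Lambda_{n-4}\|$.

In $\Lambda_m$, use $p_{m+4}\le1\otimes p_{m+3}$ and expand $Y_m=1\otimes Y_{m-1}+\lambda_m\psi_m$. The diagonal terms are $\Lambda_{m-1}$ and a term of norm at most $|\lambda_m|^2N^2r^2$. The cross term is
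$$\lambda_md_m^{-1}\operatorname{Tr}\big(p_m(1\otimes S)(\cup\otimes1^{\otimes m})\big),\qquad S=Y_{m-1}^*p_{m+3}\xi_{m+1}.$$
By (5), replacing $S$ by $Sp_{m+1}$ costs $O(|\lambda_m|L\varepsilon N^2r^2)$. After this replacement the term vanishes. Indeed, $\operatorname{Tr}_1((\cup\otimes1^{\otimes m})p_m)$ is an intertwiner from $m-1$ legs to $m+1$ legs, so $p_{m+1}$ kills it.

Summing over $m$ gives $\|\Lambda_{n-4}\|\le CN^2r^2(L^{-1}+L\varepsilon)$. ∎

### 5.3. The resulting noise

**Proposition 7.** There is a finitely supported real unit vector $(f_n)$, depending only on $N,\gamma,\varepsilon$, such that
$$H=\sum_n(-1)^nf_n\,\mathcal N_n(Z+\Xi)$$
satisfies
$$\nu(H)\le C,\qquad\nu(H+\Theta H)+\nu(H+\Theta'H)\le C\varepsilon,\tag{11}$$
$$E\big((H+H^*)^2\big)=\theta+2zR-2\zeta\operatorname{Re}R'+\Sigma,\qquad N\|\Sigma\|\le C\varepsilon(1+\gamma/N).\tag{12}$$
Here $z=\sum f_n^2z_n\in[\frac12,1]$, $\zeta=z\chi_1/d_2$, and $\theta=z+\tau(H^*H)\le C$.

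*Proof.* We have $\|\Xi\|\le CLr\le C$, so $\nu(H)\le C$.

In the exact model, Lemma 4 gives
$$\vartheta_+\Xi+\vartheta_-\Xi-\Xi=\sum_{j\ge0}(\chi_{j+1}-\chi_j)\Xi_j+\sum_{j\ge0}(\chi_j-\chi_{j+2})\vartheta_+\Xi_j+o(1),$$
and likewise for $\vartheta'$. Direct contraction in that model gives
$$\vartheta_+(\Omega_jZ)=\Omega_{j+1}Z,\qquad\vartheta_+J_j=0,$$
$$\vartheta'_+(\Omega_jZ)=0\quad(j\ge1),\qquad\vartheta'_+I_j=I_{j+1}\quad(j\ge2).$$
The two zeros come from a cap on the domain and a cup on the range.

In both cases, the right side consists of sums as in Lemma 6, terms of total size $O(1/L)$, and $o(1)$. The identity has total size $O(NL)$. After transfer, at sufficiently large levels,
$$\|\vartheta_+\Xi+\vartheta_-\Xi-\Xi\|\le Cr(L^{-1/2}+NL^2\varepsilon)\le C\varepsilon,$$
and likewise for $\vartheta'$.

The errors in Lemma 3 are $O(N\varepsilon Lr)=O(\varepsilon)$ for $\Xi$, and $O(\varepsilon)$ for $Z$ at large levels. Choose $f$ supported at large levels, with $\sum(f_{n+1}-f_n)^2$ sufficiently small. Orthogonality of levels now gives (11).

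For (12), first note that $\langle Z,J_j\rangle=0$. Indeed, $(J_j)_{ac}$ has the form $X_c(1\otimes\langle a|)$. After tracing out $\mu$, the inner product contains the factor $\sum_a(1\otimes\langle aab|)p_n$, which is zero.

Next, (7) gives $\langle Z,\sigma^j(X)Z\rangle=z_nF_{j,j+1}(X^*)^*$. Lemma 5, with (8) and (9), therefore yields
$$\langle Z,\Xi\rangle=z_n(R-\chi_1R'^*/d_2)+O(rN^{-2}+L^2\varepsilon r).$$
Also $\|\langle\Xi,\Xi\rangle\|\le CL^2r^2\le C\varepsilon/N$.

Finally, $E(H^2)=0$ by circularity. The matrix $E(HH^*)$ has scalar entries and commutes with $O_N$, so it equals $\tau(H^*H)1$. Adding these contributions proves (12). ∎

## 6. The diffusion

We use free stochastic calculus [BS]. If $Y_t$ is a noise over $\mathcal M_t$, then $Y_t(ds)$ denotes the result of replacing each $s_\mu$ by $ds_\mu(t)$. The next lemma adapts the moment proof of the Biane–Speicher inequality.

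**Lemma 8.** Suppose that $U_t$ is an admissible unitary process and that $M_t=\int_0^tU_vY_v(ds)$ is admissible. Then $\|M_t\|^2\le8\int_0^t\nu(Y_v)^2dv$.

*Proof.* Let $\mathcal X$ and $\mathcal Y$ be the self-adjoint off-diagonal $2\times2$ dilations of $U_t^*M_t\in\mathcal Q$ and $Y_t$. Put $m_j=\tau(|\mathcal X|^j)$, which is also the $j$-th moment of $|M_t|$. Apply Itô's formula to the dilation of $M_t$ and conjugate by $U_t\oplus1$. This gives
$$\dot m_{2p}=p\sum_{i+j=2p-2}\tau(\mathcal Y\mathcal X^i\mathcal Y\mathcal X^j)\le p\,\nu(Y_t)^2\sum_{i+j=2p-2}m_im_j.$$
For the inequality, replace each power of $\mathcal X$ by its absolute value, which is block diagonal with entries in $\mathcal Q_+$.

By Cauchy–Schwarz, $2m_{2a+1}m_{2b+1}\le m_{2a}m_{2b+2}+m_{2a+2}m_{2b}$. Hence
$$\dot m_{2p}\le2p\,\nu(Y_t)^2\sum_{a+b=p-1}m_{2a}m_{2b}.$$
Induction and the Catalan recursion give $m_{2p}\le\operatorname{Cat}_p\,(2\int\nu(Y_v)^2dv)^p$. Let $p\to\infty$. ∎

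Write $\Theta_u$ for $\Theta$ formed with $U=u$.

**Proposition 9.** There are $t_0>0$, an integer $n$, and an admissible unitary $V=\bar V$ such that the matrix $\Gamma=i\,t_0^{-1/2}\,u\,\Theta_u^n(s(t_0))$ satisfies
$$\operatorname{Re}\tau(\Gamma^*V)\ge N^{-3/4}/C.$$

*Proof.* Starting from $U_0=u$, we solve on successive time intervals equations of the form
$$dU=iU(H+H^*)(ds)+U\Phi\,dt,\qquad\Phi+\Phi^*=-E\big((H+H^*)^2\big).\tag{13}$$
Put $D=U-\bar U$. On each interval, the finitely many coefficients of $H$ and $\Phi$ will be bounded and Lipschitz in $U$, in operator norm, while $\|D\|<\varepsilon$. This holds because the polar parts in Lemma 1 are taken of uniformly invertible operators.

Extend the coefficients to nearby invertible matrices by evaluating them at the polar part. Picard iteration then gives a norm-continuous solution as long as $\|D\|<\varepsilon$. The iterates are admissible, so the solution is admissible. Itô's formula gives $d(UU^*)=0$, so it is unitary.

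**Step 1: creating the correlation.** Let $\delta>0$ be a small absolute constant, fixed below. Until then, the constants $C$ do not depend on $\delta$. Put
$$m=\lceil\sqrt N\rceil,\qquad n=2m,\qquad t_0=\delta^2/N,\qquad\varepsilon=1/N.$$
Let $f$ be the unit vector with $f_k$ proportional to $(m-|k-n|)_+$. On $[0,t_0]$ use
$$H=\sum_k(-1)^kf_k\mathcal N_k(Z),\qquad\Phi=-z=-\sum_kf_k^2z_k.$$
We have $\sum(f_{k+1}-f_k)^2\le C/N$. Lemma 3(2) therefore bounds $\nu(H+\Theta H)$ and $\nu(H+\Theta'H)$ by $CN^{-1/2}$. By (6) and Lemma 8,
$$\|D_t\|\le C_1\delta/N,\qquad\|U_t-u\|\le C\delta N^{-1/2},$$
with $C_1$ absolute. So the solution exists on $[0,t_0]$ if $\delta$ is small. By (5), we also have $\|w_n-u^{(n)}\|\le C(\delta+N^{-1/2})$ on this interval.

The noise $\Theta_u^n(s)$ has 2-norm 1. Its level-$n$ component is $\mathcal N_n(Z)$ formed with $u$, whose squared 2-norm is $z_n$. Its other components therefore have total 2-norm $O(1/N)$. Orthogonality of levels gives
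$$\tau\big((u\Theta_u^ns)^*U_tH_t\big)=f_n\big(z_n+O(\delta+N^{-1/2})\big)+O(1/N).$$
Since $f_n\ge N^{-1/4}/C$, the Itô isometry gives, for small $\delta$,
$$\operatorname{Re}\tau(\Gamma^*U_{t_0})=t_0^{-1/2}\int_0^{t_0}e^{-z(t_0-t)}\operatorname{Re}\tau\big((u\Theta_u^ns)^*U_tH_t\big)\,dt\ge\delta N^{-3/4}/C.\tag{14}$$

**Step 2: halving the defect.** Suppose $\|D\|\le\varepsilon/2$ at the start of an interval, and $N\gamma^6\varepsilon\le1$. Put $K=U^*D$ and $\tilde K=UKU^*$. Then
$$2\operatorname{Re}K=K^*K+1-\bar U^*\bar U,\qquad2\operatorname{Re}\tilde K=\tilde K\tilde K^*+1-\bar U\bar U^*.$$
Unitarity of $U$ gives $\operatorname{tr}(\bar U^*\bar U)=\operatorname{tr}(\bar U\bar U^*)=1$. Thus $\mathfrak d(\operatorname{Re}K)\le\varepsilon^2$ while $\|D\|\le\varepsilon$.

Take $f$ and $z$ from Proposition 7. Then $R=\frac\gamma{2z}\operatorname{Re}K$ satisfies (9). Use the corresponding $H$, and set
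$$\Phi=-\tfrac12\theta-\tfrac12\gamma K+\zeta R'-\tfrac12\Sigma.$$
By (12), this has the real part required in (13).

We have $UK=D$, $\bar D=-D$ and $\overline{UR'}=\bar UR$. The drift of $D$ is therefore
$$-(\gamma+\tfrac12\theta)D+\zeta(UR'-\bar UR)-\tfrac12\big(U\Sigma-\overline{U\Sigma}\big)=-\gamma D+O\big(\varepsilon(1+\gamma/N)\big).$$
Its martingale part is controlled by (6) and (11). By variation of constants and Lemma 8, after elapsed time $v$,
$$\|D\|\le\tfrac12e^{-\gamma v}\varepsilon+C\varepsilon(\gamma^{-1/2}+N^{-1}).$$
If $\gamma$ and $N$ exceed an absolute constant, the last term is at most $\varepsilon/8$. The solution then exists for time $2/\gamma$ and ends with $\|D\|\le\varepsilon/4$. Throughout the interval, $\|\Phi+\theta/2\|\le C\gamma\varepsilon$.

**Step 3: reaching zero defect in finite time.** After Step 1, apply Step 2 successively with
$$\varepsilon_j=2^{1-j}C_1\delta/N,\qquad\gamma_j=\lfloor(N\varepsilon_j)^{-1/6}\rfloor\qquad(j\ge0).$$
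Fix $\delta$ small enough that every $\gamma_j$ is large enough and $\sum_j2/\gamma_j\le1$.

The drifts and the seminorms $\nu(H)$ are uniformly bounded. By Lemma 8, $U_t$ converges in norm at the final time. Its limit $V$ is an admissible unitary with $V=\bar V$.

For $t\ge t_0$ the matrix $\Gamma$ lies over $\mathcal M_t$, and $\|\Gamma\|_2=1$. Hence on the $j$-th interval
$$\frac d{dt}\tau(\Gamma^*U_t)=-\tfrac12\theta_t\,\tau(\Gamma^*U_t)+O(\gamma_j\varepsilon_j),\qquad0\le\theta_t\le C.$$
The errors integrate to $O(\sum\varepsilon_j)=O(1/N)$. Together with (14), this proves the proposition for large $N$. ∎

## 7. Proof of the theorem

We use the following description of $h$ [HJK, §2]. For a neighbourhood $\mathcal O$ of the law of $(u_{ij})$, consider tuples of self-adjoint $k\times k$ matrices of norm at most 2 whose law lies in $\mathcal O$. Let $K_k(\mathcal O,\eta)$ be the least number of unitary conjugation orbits whose $\eta$-neighbourhoods cover these tuples, in the norm $(\sum_{i,j}\|X_{ij}\|_2^2)^{1/2}$. Then
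$$h(\mathcal L_N)=\sup_{\eta>0}\,\inf_{\mathcal O}\,\limsup_{k\to\infty}k^{-2}\log K_k(\mathcal O,\eta).$$

Take $V$ and $\Gamma$ from Proposition 9, and let $\rho=N^{-3/4}/C$ be the lower bound obtained there. By §2, $V$ has the law of $u$. Fix $\mathcal O$.

By [BCV], $u$ has microstates along a sequence $k\to\infty$. Taking polar parts gives unitaries $\mathbf u\in M_N(M_k(\mathbb C))$ whose blocks converge in $*$-distribution to $(u_{ij})$. Model the Brownian increments by independent complex Gaussian matrices. These are asymptotically free from the blocks of $\mathbf u$ [Vo].

Let $\boldsymbol\Gamma$ be the resulting model of $\Gamma$. The map $Y\mapsto(\mathbf uY)^{\mathsf t}\mathbf u$ is a complex-linear Hilbert–Schmidt isometry. Hence $\boldsymbol\Gamma$ is an $Nk\times Nk$ matrix with independent complex Gaussian entries of variance $1/(Nk)$.

By Kaplansky density, the entries of $V$ can be approximated in 2-norm by self-adjoint polynomial contractions in $u$ and finitely many increments. Evaluate these in the matrix model and truncate their spectra to $[-1,1]$. We obtain random microstates $\mathbf V$ such that, with probability tending to one, their law lies in $\mathcal O$ and
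$$\|\mathbf V\|_2\le2,\qquad\|\boldsymbol\Gamma\|_2\le2,\qquad\operatorname{Re}\tau(\boldsymbol\Gamma^*\mathbf V)\ge0.9\rho.$$
Here the 2-norm is the normalized one on $M_{Nk}(\mathbb C)$, which is at most the tuple norm above.

Set $\eta=\rho/20$. The group $U(k)$ has an operator-norm net of mesh $\rho/120$ with at most $(C/\rho)^{2k^2}$ points. Combine this net with an optimal orbital cover. We get a deterministic set of at most
$$K_k(\mathcal O,\eta)\,(C/\rho)^{2k^2}$$
matrices $X$ with $\|X\|_2\le3$, one of which is within $\rho/10$ of $\mathbf V$ on the above event. That matrix satisfies $\operatorname{Re}\tau(\boldsymbol\Gamma^*X)\ge\rho/2$.

For fixed $X$, the variable $\operatorname{Re}\tau(\boldsymbol\Gamma^*X)$ is centred Gaussian with variance $\|X\|_2^2/(2N^2k^2)$. It exceeds $\rho/2$ with probability at most $\exp(-\rho^2N^2k^2/36)$. The union bound gives
$$\limsup_kk^{-2}\log K_k(\mathcal O,\eta)\ge\frac{\rho^2N^2}{36}-2\log\frac C\rho.$$
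Neither $\eta$ nor the right side depends on $\mathcal O$. Thus
$$h(\mathcal L_N)\ge\frac{\sqrt N}{C}-C\log N\ge c_0\sqrt N$$
for large $N$. Finiteness is the theorem of [BV]. ∎
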